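\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{claim}[lemma]{Claim}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{definition}[lemma]{Definition}

\DeclareMathOperator{\dist}{dist}
\newcommand{\eps}{\varepsilon}
\newcommand{\cP}{\mathcal P}
\newcommand{\F}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\T}{\mathcal T}
\newcommand{\C}{\mathcal C}
\newcommand{\Hor}{\mathrm{Hor}}
\newcommand{\Ver}{\mathrm{Ver}}

\title{The Induced $C_4$ Removal Lemma and the Limits of Polynomial Removal}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Gishboliner and Shapira proved that a finite family of forbidden induced subgraphs has a removal lemma with polynomial bounds whenever it contains a bipartite graph, a co-bipartite graph and a split graph. This criterion misses the $4$-cycle, which was the last open case of a question of Alon from 2001, and for which the best known bound was exponential.

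We prove that the induced $C_4$ removal lemma has polynomial bounds, as conjectured by Gishboliner and Shapira. Hence a single graph has a polynomial induced removal lemma if and only if it is both bipartite and co-bipartite. We then show that finite families admit no such characterization. It is undecidable whether a given finite family has a polynomial induced removal lemma, even among families containing $C_4$. The same construction gives a finite family for which exponential bounds are necessary.
\end{abstract}

\section{Introduction}

How much of a graph must one see in order to detect that it is far from satisfying a given property? We study this question for hereditary properties, namely those which pass to induced subgraphs. For an $n$-vertex graph $G$, let $\dist(G,\cP)$ be the least number of edge additions and deletions that make $G$ satisfy $\cP$, divided by $n^2$. The graph is \emph{$\eps$-far} from $\cP$ if $\dist(G,\cP)\ge\eps$.

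\begin{definition}\label{def:test}
For a hereditary property $\cP$, let $f_\cP(\eps)$ be the least $s$ such that in every $n$-vertex graph which is $\eps$-far from $\cP$, a uniformly random set of $\min(s,n)$ vertices induces a graph outside $\cP$ with probability at least $2/3$. The property is \emph{easily testable} if $f_\cP(\eps)$ is bounded by a polynomial in $1/\eps$.
\end{definition}

The triangle removal lemma of Ruzsa and Szemer\'edi \cite{RS} says that $f_\cP(\eps)$ is finite for triangle-freeness. Finiteness was extended to finitely many forbidden induced subgraphs in \cite{AFKS}, and to all hereditary properties by Alon and Shapira \cite{hereditary}. These results rest on regularity lemmas and give bounds of tower type or worse. It is a basic open-ended problem to identify the properties which are easily testable; see \cite{AF} and the survey \cite{survey}.

Write $\cP^*_\F$ for the property of having no induced subgraph in the family $\F$, and $\cP^*_F$ when $\F=\{F\}$. A graph is \emph{co-bipartite} if its complement is bipartite, and \emph{split} if it is the union of a clique and an independent set. Our starting point is the following pair of criteria.

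\begin{theorem}[Gishboliner and Shapira \cite{GS}]\label{thm:GS}
Let $\F$ be a finite family of graphs.
\begin{enumerate}
\item If $\F$ contains a bipartite graph, a co-bipartite graph and a split graph, then $\cP^*_\F$ is easily testable.
\item If $\cP^*_\F$ is easily testable, then $\F$ contains a bipartite graph and a co-bipartite graph.
\end{enumerate}
\end{theorem}

We close the gap between these two conditions for a single forbidden graph. We also show that for finite families no effective criterion can close it.

\subsection{The case of a single forbidden subgraph}

Alon \cite{Alon} asked for which graphs $F$ the property $\cP^*_F$ is easily testable. Alon and Shapira \cite{induced} settled every case except for the four-vertex path, the $4$-cycle $C_4$ and its complement. Alon and Fox \cite{AF} dealt with the path. The problem for $C_4$ was raised again in \cite{AF,CF}. Gishboliner and Shapira \cite{GSC4} proved an upper bound of $2^{\mathrm{poly}(1/\eps)}$ and conjectured that a polynomial bound holds. To our knowledge, their bound has remained the best one.

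Our main result proves this conjecture. A \emph{hole} is an induced cycle of length at least $4$. For $4\le\ell\le\infty$, let $\cH_\ell$ be the property of having no hole of length at most $\ell$. Thus $\cH_4=\cP^*_{C_4}$, and $\cH_\infty$ is chordality.

\begin{theorem}\label{thm:C4}
There is an absolute constant $C$ such that for every $4\le\ell\le\infty$ and $\eps\in(0,\frac12)$,
\[
f_{\cH_\ell}(\eps)\le C\eps^{-74}.
\]
In particular, every $n$-vertex graph which is $\eps$-far from being induced $C_4$-free contains $\Omega(\eps^{296}n^4)$ induced copies of $C_4$. Moreover, for every graph $G$, a random set $S$ of at most $C\eps^{-74}$ vertices satisfies $|\dist(G[S],\cH_\ell)-\dist(G,\cH_\ell)|<\eps$ with probability at least $2/3$.
\end{theorem}

We have not tried to optimize the exponent. For $\ell=\infty$, polynomial bounds were obtained by de Joannis de Verclos \cite{Verclos} for testing, and by Fiat and Ron \cite{FR} for estimating the distance. For $\ell=4$, the last assertion improves an exponential bound from \cite{FR}.

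Theorem \ref{thm:C4} completes the answer to Alon's question. For a single graph, the split hypothesis in Theorem \ref{thm:GS} can be dropped.

\begin{theorem}\label{thm:single}
Let $F$ be a graph on at least two vertices. Then $\cP^*_F$ is easily testable if and only if $F$ is both bipartite and co-bipartite.
\end{theorem}

\subsection{The case of finitely many forbidden subgraphs}

One would now like a version of Theorem \ref{thm:single} for all finite families. It is shown in \cite{GS} that neither condition in Theorem \ref{thm:GS} is a characterization. We show that no condition which can be checked by an algorithm is one.

A \emph{tile system} $\T$ consists of a set $[t]$ of tiles and two relations $\Hor,\Ver\subseteq[t]^2$. A \emph{tiling} of $\Lambda\subseteq\mathbb Z^2$ is a map $\tau:\Lambda\to[t]$ such that $(\tau(i-1,j),\tau(i,j))\in\Hor$ and $(\tau(i,j-1),\tau(i,j))\in\Ver$ whenever the points involved lie in $\Lambda$. Berger \cite{Berger} proved that no algorithm decides whether a given tile system tiles $\mathbb Z^2$.

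\begin{theorem}\label{thm:undecidable}
There is an algorithm which, given a tile system $\T$, outputs a finite family $\F$ with $C_4\in\F$ such that the following hold.
\begin{enumerate}
\item If $\T$ tiles $\mathbb Z^2$, then $f_{\cP^*_\F}(\eps)\ge 2^{c\eps^{-1/4}}$ for some $c=c(\T)>0$ and all small enough $\eps$.
\item If $\T$ does not tile $\mathbb Z^2$, then $\cP^*_\F$ is easily testable.
\end{enumerate}
Consequently, it is undecidable whether $\cP^*_\F$ is easily testable for a given finite family $\F$.
\end{theorem}

A system with one unrestricted tile shows that Theorem \ref{thm:C4} does not extend to all finite families containing $C_4$. An infinite family exhibiting this failure was found in \cite{GSC4}. The lower bounds we know of for finite families of graphs, such as those in \cite{RS,Alon,induced,GS}, come from Behrend-type sets and are quasi-polynomial, whereas item 1 is exponential. Exponential lower bounds were recently obtained for ordered binary matrices \cite{OpenAI,Wang}.

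\subsection{Some remarks about the proofs}

As in \cite{GSC4}, we use the fact that an induced $C_4$-free graph consists of a few cliques and a sparse part, with nested neighborhoods between any two cliques. The exponential loss in \cite{GSC4} comes from refining all of these nested structures at once. We instead approximate the graph by one with few \emph{maximal} cliques. Fiat and Ron \cite{FR} did this for chordal graphs by shortening a clique tree, and our treatment of the sparse part follows \cite{GSC4,Verclos,FR}.

An induced $C_4$-free graph need not have a clique tree. It has $O(n^2)$ maximal cliques \cite{Farber}, but we need a bound independent of $n$. The main new ingredient is Lemma \ref{lem:private}: if the vertices are covered by $k$ cliques, then all but $O(k^{12})$ maximal cliques contain a vertex or an edge lying in no other maximal clique. Deleting such an edge creates no hole, a fact familiar from chordal graphs \cite{RTL}. We delete such edges for as long as we can, while protecting a few cliques which cover most of the edges. Only few maximal cliques survive. To pass from this structure to a removal lemma we use the property covers of \cite{FR}.

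In Theorem \ref{thm:undecidable}, the forbidden graphs express rules which force one edge from three others. The hard graph uses these rules to propagate edges down a binary tree, until a contradiction appears on an exponentially sparse set. This mechanism, including the use of marker vertices and protected pairs, is adapted from the constructions for ordered matrices in \cite{OpenAI,Wang}. Here the rules are arranged so that a long propagation requires a large tiled square, and we prove that bounded propagation implies easy testability. The outcome is reminiscent of the undecidability of boundedness for Datalog programs \cite{GMSV}.

\subsection{Organization}

Section \ref{sec:easy} contains the proofs of Theorems \ref{thm:C4} and \ref{thm:single}, and Section \ref{sec:hard} contains the proof of Theorem \ref{thm:undecidable}. Logarithms are natural. We write $N(v)$ for the neighborhood of $v$, and $N[v]=N(v)\cup\{v\}$. A vertex is \emph{simplicial} if its neighborhood is a clique. Such a vertex lies in no hole.

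\section{Easily Testable Properties}\label{sec:easy}

A \emph{template} is a finite set $\Sigma$ of labels with a symmetric function $\varphi:\Sigma^2\to\{0,1,*\}$. Under a labeling $g:V(G)\to\Sigma$, a pair $uv$ of distinct vertices is \emph{violated} if it is an edge and $\varphi(g(u),g(v))=0$, or if it is a non-edge and $\varphi(g(u),g(v))=1$. A graph \emph{fits} the template if it has a labeling with no violated pair.

\begin{definition}\label{def:cover}
An \emph{$(\eps,N,q)$-cover} of $\cP$ is a set of at most $N$ templates, each with at most $q$ labels, such that
\begin{enumerate}
\item[(a)] every graph which fits one of the templates satisfies $\cP$;
\item[(b)] every $n$-vertex graph satisfying $\cP$ can be made to fit one of the templates by changing at most $\eps n^2$ pairs.
\end{enumerate}
\end{definition}

The first lemma shows that both $N$ and $q$ may be exponentially large. It is essentially known from \cite{FR}, which builds on \cite{GGR,AE}. We include a proof of the form we need.

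\begin{lemma}\label{lem:sample}
There is an absolute constant $C_0$ such that the following holds. Let $\eps\in(0,\frac12)$, let $\cP$ be a hereditary property with an $(\eps/4,N,q)$-cover, where $q\ge2$, and let $s$ be a positive integer with
\[
s\ge C_0\big(\eps^{-2}\log(2N)+\eps^{-5}\log^2(qs)\big).
\]
Then in every graph $G$ on at least $s$ vertices, a random $s$-set $S$ satisfies $|\dist(G[S],\cP)-\dist(G,\cP)|<\eps$ with probability at least $2/3$. In particular, $f_\cP(\eps)\le s$.
\end{lemma}

Call a set of vertices \emph{private} if it is contained in exactly one maximal clique. The next lemma is the heart of the proof.

\begin{lemma}\label{lem:private}
Let $H$ be an induced $C_4$-free graph whose vertex set is a union of $k$ cliques. Then all but at most $k^{12}/6$ of the maximal cliques of $H$ contain a private set of one or two vertices.
\end{lemma}

We will deduce from it the following structure theorem.

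\begin{lemma}\label{lem:structure}
Let $k\ge2$ and let $G\in\cH_\ell$ have $n$ vertices. By deleting at most $5n^2/\sqrt k$ edges, one can obtain a graph $G'$ with a vertex partition $X\cup Y$ such that
\begin{enumerate}
\item $G'[X]$ satisfies $\cH_\ell$ and has at most $k^{12}$ maximal cliques;
\item $Y$ is independent in $G'$, and all of its vertices are simplicial in $G'$.
\end{enumerate}
\end{lemma}

Finally, let $H^*$ be the graph whose vertices are the nonempty cliques of $H$, in which two distinct cliques are adjacent when their union is a clique.

\begin{lemma}\label{lem:star}
If $H\in\cH_\ell$ then $H^*\in\cH_\ell$.
\end{lemma}

These four lemmas are proved in Subsection \ref{subsec:aux}. We first use them to construct a cover.

\begin{proposition}\label{prop:cover}
Let $k\ge2$ and $M=k^{12}$. Then $\cH_\ell$ has a $(5/\sqrt k,\,M2^{M^3},\,2^M+M)$-cover.
\end{proposition}

\begin{proof}
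Let $H\in\cH_\ell$ have maximal cliques $K_1,\dots,K_m$, where $m\le M$. For $i,j\in[m]$ put
\[
I(i,j)=\{p\in[m]:K_i\cap K_j\subseteq K_p\}.
\]
Call $L\subseteq[m]$ \emph{convex} if $I(i,j)\subseteq L$ for all $i,j\in L$. We define a template whose labels are the nonempty convex sets and the points of $[m]$. For convex sets $L,L'$ and points $i,j$, let
\[
\varphi(L,L')=\begin{cases}1&L\cap L'\ne\emptyset\\0&\text{otherwise,}\end{cases}
\qquad
\varphi(i,L)=\begin{cases}*&i\in L\\0&\text{otherwise,}\end{cases}
\qquad
\varphi(i,j)=0.
\]
The template has at most $2^M+M$ labels. It depends only on $m$ and $I$, so at most $M2^{M^3}$ templates arise as $H$ varies. We claim that they form a cover.

For (b), apply Lemma \ref{lem:structure} and take $H=G'[X]$. Label $v\in X$ by the convex set $\{i:v\in K_i\}$. Label $y\in Y$ by a point $i$ with $N_{G'}(y)\subseteq K_i$. No pair of $G'$ is violated.

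For (a), suppose that a graph fitting the template of $H$ has a hole of length $r\le\ell$. Vertices labeled by points are simplicial. So the hole is labeled by convex sets $L_1,\dots,L_r$, with indices modulo $r$, where consecutive sets meet and non-consecutive sets are disjoint. Choose $i_j\in L_j\cap L_{j+1}$ and put $Q_j=K_{i_{j-1}}\cap K_{i_j}$. Then $Q_j\cup Q_{j+1}\subseteq K_{i_j}$ is a clique. If $j,j'$ are distinct and non-consecutive, then $Q_j\cup Q_{j'}$ is not a clique. Otherwise it would lie in some $K_p$, and convexity would give $p\in L_j\cap L_{j'}$. These two facts imply that $Q_1,\dots,Q_r$ are nonempty and distinct, and form a hole in $H^*$. This contradicts Lemma \ref{lem:star}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:C4}]
Apply Proposition \ref{prop:cover} with $k=\lceil400/\eps^2\rceil$. We get an $(\eps/4,N,q)$-cover with $\log N=O(\eps^{-72})$ and $\log q=O(\eps^{-24})$. Hence Lemma \ref{lem:sample} applies with some $s=O(\eps^{-74})$. If $n<s$ we sample the whole graph. This gives the first and last assertions.

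Now let $G$ be $\eps$-far from $\cH_4$. If $n\ge s$, a given $4$-set lies in the sample with probability at most $(s/n)^4$, so $G$ has at least $\frac23(n/s)^4$ induced copies of $C_4$. If $n<s$, this bound holds because $G$ has at least one copy.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:single}]
Necessity is item 2 of Theorem \ref{thm:GS}. Conversely, a graph which is both bipartite and co-bipartite is a union of two cliques of size at most two, so it has at most four vertices. Every graph on at most four vertices is split, except for $C_4$ and its complement. If $F$ is split we apply item 1 of Theorem \ref{thm:GS}. Otherwise we apply Theorem \ref{thm:C4}, taking complements if necessary.
\end{proof}

\subsection{Proofs of the auxiliary lemmas}\label{subsec:aux}

We start with three standard facts; see \cite{GHS,GSC4} for similar statements.

\begin{claim}\label{claim:basic}
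Let $H$ be induced $C_4$-free.
\begin{enumerate}
\item The common neighbors of two distinct non-adjacent vertices form a clique.
\item If $X$ is a clique and $u,v$ are adjacent, then one of $N[u]\cap X$ and $N[v]\cap X$ contains the other.
\item If $H$ has $m$ non-edges, then deleting at most $2\sqrt{2m}$ vertices leaves a clique.
\end{enumerate}
\end{claim}

\begin{proof}
Item 1 is immediate. If item 2 fails, pick $x\in X\cap N[u]\setminus N[v]$ and $y\in X\cap N[v]\setminus N[u]$. Then $xuvy$ is an induced $C_4$. For item 3, take a maximal collection of disjoint non-edges, say $t$ of them. Deleting their $2t$ endpoints leaves a clique. There is a further non-edge between any two of them, so $m\ge t+\binom t2\ge t^2/2$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:private}]
Partition $V(H)$ into cliques $X_1,\dots,X_k$, some possibly empty. Let $K$ be a maximal clique. A \emph{face} of $K$ is an inclusion-maximal member of the family $\{N(x)\cap K:x\notin K\}$. A \emph{witness} of a face $S$ is a vertex $x\notin K$ with $N(x)\cap K=S$. Every face is a proper subset of $K$. If $S$ is a face with witness $x$, and $u$ is any vertex of $K\setminus S$, then
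\begin{enumerate}
\item[(i)] every $w\notin K$ which is adjacent to all of $S$ is a witness of $S$;
\item[(ii)] $K=\bigcap_{w\in S\cup\{u\}}N[w]$;
\item[(iii)] $S=N(u)\cap N(x)$.
\end{enumerate}
Here (i) is the maximality of $S$. It shows that no vertex outside $K$ is adjacent to all of $S\cup\{u\}$, which gives (ii). For (iii), note that $N(u)\cap N(x)$ is a clique containing $S$. By (ii) it lies in $K$, and hence in $K\cap N(x)=S$.

Suppose that $K$ has at most two faces. For each face choose a vertex of $K$ outside it; if there are no faces, choose any vertex of $K$. The chosen set is contained in no face, so no vertex outside $K$ is adjacent to all of it. It is therefore private. It remains to count the maximal cliques with at least three faces.

Let $K$ be such a clique. Its faces are pairwise incomparable, hence nonempty. By item 2 of Claim \ref{claim:basic}, witnesses of different faces of $K$ are distinct and non-adjacent. For each face $S$ fix a witness $x$ and a vertex $u\in K\setminus S$, say $u\in X_a$ and $x\in X_b$. As $S$ is a clique, the same item lets us choose $y,z\in S$ such that
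\begin{equation}\label{eq:min}
N[y]\cap X_b\subseteq N[w]\quad\text{and}\quad N[z]\cap X_a\subseteq N[w]\qquad\text{for all }w\in S.
\end{equation}
The \emph{type} of $(K,S)$ is the quadruple in $[k]^4$ recording which of $X_1,\dots,X_k$ contain $u,x,y,z$. Different faces of $K$ have different types, since their witnesses are non-adjacent.

We claim that if $(K,S)$ and $(K',S')$ have the same type and $K\ne K'$, then
\begin{equation}\label{eq:direction}
x\in K'\quad\text{or}\quad x'\in K,
\end{equation}
where primes mark the vertices chosen for $(K',S')$. Suppose that \eqref{eq:direction} fails. The vertices $y,y'$ are equal or adjacent, so by symmetry we may assume $N[y]\cap X_b\subseteq N[y']$. Since $x\in N[y]\cap X_b$, applying \eqref{eq:min} to $S'$ shows that $x$ is adjacent to all of $S'$. By (i), $x$ is a witness of $S'$.

So $S$ and $S'$ have a common witness $x$, and from now on this is all we use about witnesses. The situation is again symmetric, and we may assume $N[z]\cap X_a\subseteq N[z']$. Since $u\in N[z]\cap X_a$, we get from \eqref{eq:min} that $u\in N[w]$ for every $w\in S'$. Also $u\in N[u']$, because $u,u'\in X_a$. Hence $u\in K'$ by (ii). As $u$ is not adjacent to $x$, it lies in $K'\setminus S'$. Now (iii) gives $S'=N(u)\cap N(x)=S$, and then (ii) gives $K'=K$. This contradiction proves the claim.

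Suppose that two distinct maximal cliques $K,K'$ share three types. Let $x_1,x_2,x_3$ and $x_1',x_2',x_3'$ be the corresponding witnesses. By \eqref{eq:direction}, either two of the $x_i$ lie in $K'$ or two of the $x_i'$ lie in $K$. Both are impossible, because each of the two triples is independent. So a set of three types is shared by no two cliques, and at most $\binom{k^4}{3}\le k^{12}/6$ maximal cliques have three or more faces.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:structure}]
For $i=1,\dots,k$, let $X_i$ be a largest clique of $G-(X_1\cup\dots\cup X_{i-1})$. Let $X$ be the union of these cliques and let $Y=V(G)\setminus X$. Every clique inside $Y$ has at most $|X_k|\le n/k$ vertices.

We first choose some \emph{protected} cliques. Protect $X_1,\dots,X_k$. For $i<j$ with $X_i\ne\emptyset$, use Claim \ref{claim:basic} to order $X_i=\{v_1,\dots,v_m\}$ so that the sets $N(v_p)\cap X_j$ decrease with $p$. Protect the clique
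\[
\{v_1,\dots,v_p\}\cup\big(N(v_p)\cap X_j\big)
\]
for each $p\le m$ which is a positive multiple of $\lceil m/k\rceil$. The neighbors in $X_i$ of a vertex $w\in X_j$ form an initial segment, so these cliques cover all but at most $m/k$ of the edges from $w$ to $X_i$. In total there are at most $k+k\binom k2\le k^3$ protected cliques, and they cover all but at most $n^2/(2k)$ edges of $G[X]$.

Among the spanning subgraphs of $G[X]$ which satisfy $\cH_\ell$ and contain all protected cliques, let $H$ have the fewest edges. We claim that every private edge $uv$ of $H$ lies in a protected clique. If not, then by minimality $H-uv$ has a hole of length at most $\ell$. In $H$, this cycle has $uv$ as its only chord. The chord divides it into two shorter induced cycles, which must be triangles. So $u$ and $v$ have two non-adjacent common neighbors, and $uv$ is not private.

Thus every private set of one or two vertices of $H$ lies in a protected clique, and that clique is itself private. It follows that at most $k^3$ maximal cliques contain such a set. By Lemma \ref{lem:private}, $H$ has at most $k^3+k^{12}/6\le k^{12}$ maximal cliques.

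We turn to $Y$. For $y\in Y$, let $m_y$ be the number of non-edges of $G$ inside $N_G(y)$, and let $m'_y$ be the number of non-edges of $H$ inside $N_G(y)\cap X$. A non-edge of $G$ has at most $n/k$ common neighbors in $Y$, since they form a clique. Hence
\[
\sum_{y\in Y}m_y\le\frac{n^3}{2k}\qquad\text{and}\qquad\sum_{y\in Y}m'_y\le\frac{n^3}{2k}+n\cdot\frac{n^2}{2k}=\frac{n^3}{k}.
\]
By item 3 of Claim \ref{claim:basic}, each $y$ has at most $n/k+2\sqrt{2m_y}$ neighbors in $Y$. The Cauchy--Schwarz inequality gives $e(Y)\le n^2/(2k)+n^2/\sqrt k$. Delete all edges inside $Y$. Applying the same item in $H$, delete at most $2\sqrt{2m'_y}$ edges from each $y$ to $X$ so that its remaining neighbors form a clique of $H$. This removes at most $2\sqrt2\,n^2/\sqrt k$ edges, again by Cauchy--Schwarz. Finally, replace $G[X]$ by $H$. Altogether we have deleted at most $n^2/k+(1+2\sqrt2)n^2/\sqrt k\le5n^2/\sqrt k$ edges.
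\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:star}]
Suppose not, and choose a hole $Q_1,\dots,Q_r$ of $H^*$ with $r\le\ell$ which minimizes $\sum|Q_j|$. The $Q_j$ are not all singletons, since $H\in\cH_\ell$, so assume $|Q_1|\ge2$. Pick $v\in Q_1$ such that $\{v\}\cup Q_3$ is not a clique. The union of $\{v\}$ with each of $Q_r,Q_1,Q_2$ is a clique. The only vertex of the hole with this property is $Q_1$, so $\{v\}$ is not on the hole. Let $j\in\{4,\dots,r\}$ be least such that $\{v\}$ is adjacent to $Q_j$. Then $\{v\},Q_2,\dots,Q_j$ is a hole of length at most $\ell$ with a smaller sum, a contradiction.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:sample}]
Let $n=|V(G)|$ and $\delta=\dist(G,\cP)$, and generate $S$ as a random sequence $v_1,\dots,v_s$ of distinct vertices. We use the following consequence of Azuma's inequality. Given a set of pairs, the number of them lying in a random subset of a prescribed size at most $s$ deviates from its mean by $\eps s^2/4$ or more with probability at most $\eta:=2e^{-\eps^2s/32}$. To see this, expose the elements one at a time, and note that exchanging one element changes the count by at most $s$. Put
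\[
\gamma=\eps/16,\qquad b=\lceil120/\eps\rceil,\qquad t=\lceil\gamma^{-2}\log(2qs)\rceil,\qquad d=bt.
\]
If $C_0$ is large enough, then $d\le\eps s/20$ and $N(qs)^d\eta\le1/10$.

Fix $\delta n^2$ pairs whose change makes $G$ satisfy $\cP$. On average, $S$ contains at most $\delta s^2$ of them. As $\cP$ is hereditary, $\dist(G[S],\cP)<\delta+\eps$ with probability at least $9/10$.

For the other inequality we may assume $\delta\ge\eps$. Fix a partition $V_1,\dots,V_b$ of $V(G)$ into parts of size at most $\lceil n/b\rceil$, and let $S_i=S\cap V_i$. The mean of $\sum_i\binom{|S_i|}2$ is at most $s^2/(2b)$. So with probability at least $9/10$,
\begin{equation}\label{eq:inside}
\sum_i\binom{|S_i|}{2}\le\eps s^2/24.
\end{equation}

A \emph{code} consists of a template from the cover and lists $W_1,\dots,W_b$, each made of $t$ entries $(j,\beta)\in[s]\times\Sigma$. There are at most $N(qs)^d$ codes. Given the sample, a code defines a labeling $g$ of all of $G$. A vertex $v\in V_i$ receives the label $\alpha$ which minimizes the number of entries $(j,\beta)$ of $W_i$ for which $v\ne v_j$ and the labels $\alpha,\beta$ violate the pair $vv_j$. Ties are broken by a fixed order.

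Fix a code, and condition on the at most $d$ vertices $v_j$ which it mentions. This determines $g$. By property (a) of the cover, $g$ violates at least $\delta n^2$ pairs. At least $\delta n^2-dn\ge(\delta-d/s)n^2$ of them avoid the conditioned vertices. The expected number of these pairs inside the rest of the sample is at least
\[
(\delta-d/s)(s-d)(s-d-1)\ge(\delta-4d/s)s^2\ge(\delta-\eps/5)s^2.
\]
By the union bound, with probability at least $9/10$,
\begin{equation}\label{eq:codes}
\text{the labeling defined by every code violates more than $(\delta-\eps/2)s^2$ pairs in $S$.}
\end{equation}

It suffices to show that \eqref{eq:inside} and \eqref{eq:codes} imply $\dist(G[S],\cP)>\delta-\eps$. Otherwise, property (b) gives a template and a labeling $g_0$ of $S$ with at most $(\delta-3\eps/4)s^2$ violated pairs. We choose $W_1,\dots,W_b$ in turn, and obtain $g_i$ from $g_{i-1}$ by relabeling $S_i$ as $W_i$ prescribes.

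For $v\in S_i$ and $\alpha\in\Sigma$, let $c(v,\alpha)$ be the number of $w\in S\setminus\{v\}$ for which the labels $\alpha,g_{i-1}(w)$ violate $vw$. Let $W_i$ consist of $t$ entries $(j,g_{i-1}(v_j))$, with the indices $j$ independent and uniform. By Hoeffding's inequality and $2qs\,e^{-2\gamma^2t}<1$, some choice of $W_i$ estimates all the ratios $c(v,\alpha)/s$ to within $\gamma$. For this choice,
\[
c(v,g_i(v))\le c(v,g_{i-1}(v))+2\gamma s\qquad\text{for all }v\in S_i.
\]
So the number of violated pairs between $S_i$ and $S\setminus S_i$ grows by at most $2\gamma s|S_i|+2\binom{|S_i|}2$, and the number inside $S_i$ grows by at most $\binom{|S_i|}2$. By \eqref{eq:inside}, the total growth over all $i$ is at most $2\gamma s^2+\eps s^2/8=\eps s^2/4$. The final labeling $g_b$ is the restriction to $S$ of the labeling defined by a code, and this contradicts \eqref{eq:codes}.
\end{proof}

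\section{Tilings and Hard to Test Properties}\label{sec:hard}

In this section we prove Theorem \ref{thm:undecidable}. We define $\F$ in Subsection \ref{subsec:family}, and prove the two items of the theorem in Subsections \ref{subsec:tiles} and \ref{subsec:notiles}. Undecidability then follows from Berger's theorem. Throughout, $\T$ is a fixed tile system with $t$ tiles, and $r=2t+5$.

\subsection{The construction of the family $\F$}\label{subsec:family}

A \emph{frame} of a graph is a partition of its vertices into nine possibly empty sets $Z_1,\dots,Z_5$, $A,A^*,B,B^*$ with the following properties, where $Z=Z_1\cup\dots\cup Z_5$.
\begin{itemize}
\item Each $Z_i$ is a clique, completely joined to $Z_{i\pm1}$ and with no edges to $Z_{i\pm2}$ (indices modulo $5$).
\item $A\cup A^*$ is a clique and $B\cup B^*$ is an independent set.
\item The neighborhood in $Z$ of a vertex of $A$, $A^*$, $B^*$, $B$ is $Z$, $Z_1\cup Z_2$, $Z_1$, $\emptyset$, respectively.
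\end{itemize}
The edges between the two \emph{sides} $A\cup A^*$ and $B\cup B^*$ are arbitrary. The set $Z$ serves to identify the parts.

\begin{claim}\label{claim:frame}
In a graph with a frame, every hole is a $5$-cycle $z_1\dots z_5$ with $z_i\in Z_i$. Given such a cycle, the part containing a vertex $v$ is determined by $N[v]\cap\{z_1,\dots,z_5\}$.
\end{claim}

\begin{proof}
The vertices of $B\cup B^*$ are simplicial. Once they are deleted, the vertices of $A^*$ are simplicial and those of $A$ are adjacent to all other vertices. So every hole lies in $Z$. It meets each $Z_i$ at most once, and therefore exactly once. The nine parts give nine different intersections with the cycle.
\end{proof}

The vertices of $A^*\cup B^*$ are called \emph{markers}, and the bipartite graph between $A^*$ and $B^*$ is the \emph{marker graph}. Two markers on the same side are \emph{twins} if they have the same neighbors on the other side.

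For a tile $\tau$, let $R_\tau$ be the tree obtained by gluing three paths, with $1$, $\tau+1$ and $2t+2-\tau$ edges, at a common endpoint called the center. These trees have $r$ vertices each, are pairwise non-isomorphic, and have no nontrivial automorphisms. In none of them do two vertices have the same neighborhood. Fix three vertices in each of the two color classes of $R_\tau$.

A \emph{rule} $\rho$ with tile $\tau_\rho=\tau$ is an induced copy of $R_\tau$ in the marker graph, with center in $A^*$. The neighborhoods in $A$ of its three fixed vertices in $B^*$ are denoted by $A_\rho^0,A_\rho^1,A_\rho^2$. The neighborhoods in $B$ of its three fixed vertices in $A^*$ are denoted by $B_\rho^0,B_\rho^1,B_\rho^2$.

\begin{definition}\label{def:valid}
A frame is \emph{valid} if the following hold for all rules $\rho,\sigma$ and all $i,j\in\{0,1\}$.
\begin{enumerate}
\item[(V1)] Each component of the marker graph has at most $r$ twin classes.
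\item[(V2)] $A_\rho^i$ and $A_\sigma^j$ are equal or disjoint. If $A_\rho^1$ meets $A_\sigma^1$, then $A_\rho^0=A_\sigma^0$. The same holds with $B$ in place of $A$.
\item[(V3)] If $A_\rho^1$ meets $A_\sigma^0$ and $B_\rho^1$ meets $B_\sigma^1$, then $(\tau_\rho,\tau_\sigma)\in\Hor$. If $A_\rho^1$ meets $A_\sigma^1$ and $B_\rho^1$ meets $B_\sigma^0$, then $(\tau_\rho,\tau_\sigma)\in\Ver$.
\item[(V4)] If $a,a'\in A_\rho^i$ and $b,b'\in B_\rho^j$, and $ab',a'b',a'b$ are edges, then $ab$ is an edge.
\item[(V5)] If $a\in A_\rho^1\cap A_\rho^2$, $b\in B_\rho^1\cap B_\rho^2$, $a'\in A_\rho^0$, $b'\in B_\rho^0$, and $ab',a'b',a'b$ are edges, then $ab$ is an edge.
\end{enumerate}
Let $\cP_\T$ be the property of satisfying $\cH_5$ or having a valid frame.
\end{definition}

By (V1), a rule uses one vertex from each twin class of its component. By the choice of the trees $R_\tau$, all rules in one component then have the same tile and the same six sets. We regard them as a single rule. Condition (V4) says that every component of the bipartite graph between $A_\rho^i$ and $B_\rho^j$ is complete bipartite.

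\begin{lemma}\label{lem:finite}
Let $\F$ consist of the graphs on at most $5+10(r+1)^2$ vertices which do not satisfy $\cP_\T$. Then $\F$ can be computed from $\T$, it contains $C_4$, and $\cP^*_\F=\cP_\T$.
\end{lemma}

\begin{proof}
Membership in $\cP_\T$ can be checked by exhaustive search, and $C_4\notin\cP_\T$ by Claim \ref{claim:frame}. A valid frame restricts to a valid frame of every induced subgraph, so $\cP_\T$ is hereditary.

If a partition into nine parts is not a valid frame, then this is certified by at most $(r+1)^2$ vertices. For the frame conditions and (V2)--(V5), two rules and four further vertices suffice. For (V1), one representative from each twin class of the offending component gives a connected graph. Take $r+1$ representatives which are still connected, and a distinguishing vertex for every two of them on the same side.

Now let $G\notin\cP_\T$. We must find a member of $\F$ in $G$, so we may assume that $G$ has no induced $C_4$. Then it has an induced $C_5$. Consider the ten ways of naming its vertices $z_1,\dots,z_5$ in cyclic order. For each of them, either some vertex is attached to the cycle in a way that matches none of the nine parts, or the resulting partition is not a valid frame. Let $U$ consist of the cycle and a certificate for each of the ten failures. Then $G[U]\notin\cH_5$, and by Claim \ref{claim:frame} it has no valid frame. Hence $G[U]\in\F$.
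\end{proof}

\subsection{Proof of item 1 of Theorem \ref{thm:undecidable}}\label{subsec:tiles}

Let $\tau$ be a tiling of $\mathbb Z^2$, let $h\ge1$, and let $w$ be a positive multiple of $2^h$. We build a graph $G$ with a frame, out of \emph{classes} of $w$ vertices each. Each of $Z_1,\dots,Z_5$ is a class. Each of $A$ and $B$ is a union of $h+2$ classes, denoted by $A_0,\dots,A_{h+1}$ and $B_0,\dots,B_{h+1}$.

For $i\le h$, every vertex of $A_i$ or $B_i$ carries a binary string of length $i$, and within a class all strings are used equally often. The vertices of $A_{h+1}$ and $B_{h+1}$ carry the empty string. Join $a\in A$ to $b\in B$ if one of their strings is a prefix of the other, except that there are no edges between $A_{h+1}$ and $B_{h+1}$.

We create the following $2h^2+1$ rules.
\begin{itemize}
\item For $i,j\in[h]$ and $x\in\{0,1\}$, the rule $\rho=\rho(i,j,x)$ has tile $\tau(i,j)$ and
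\[
A_\rho^0=A_{i-1},\qquad A_\rho^1=A_i,\qquad B_\rho^0=B_{j-1},\qquad B_\rho^1=B_j.
\]
The sets $A_\rho^2$ and $B_\rho^2$ consist of those vertices of $A_i$ and $B_j$ whose bit in position $\min(i,j)$ equals $x$.
\item The \emph{last} rule $\rho$ has tile $\tau(h+1,h+1)$ and
\[
A_\rho^0=A_h,\qquad A_\rho^1=A_\rho^2=A_{h+1},\qquad B_\rho^0=B_h,\qquad B_\rho^1=B_\rho^2=B_{h+1}.
\]
\end{itemize}
Each rule gets its own component of the marker graph, obtained from the appropriate tree by replacing every vertex with a class. The six fixed classes are joined to the six prescribed sets. The other classes have no neighbors in the part $A$ or $B$ of the opposite side. Altogether $G$ has $L=5+2(h+2)+(2h^2+1)r=O(h^2)$ classes and $n=Lw$ vertices.

\begin{claim}\label{claim:rare}
If $s<2^{h/2-1}$, then a random $s$-set induces a graph satisfying $\cP_\T$ with probability more than $3/4$.
\end{claim}

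\begin{proof}
Conditions (V1), (V2) and (V4) hold in $G$ by construction, and (V3) holds because $\tau$ is a tiling. Consider (V5) for $\rho(i,j,x)$, and put $m=\min(i,j)$. The strings of $a,b',a',b$ have length at least $m-1$, so the three edges force them to agree on the first $m-1$ bits. The strings of $a$ and $b$ also agree in position $m$, so $ab$ is an edge.

Thus only the last rule can be violated, and a violation uses an edge between $A_h$ and $B_h$. There are $2^{-h}w^2$ such edges. The sample contains one with probability at most $s^22^{-h}<1/4$.
\end{proof}

\begin{claim}\label{claim:far}
$G$ is $L^{-2}$-far from $\cP_\T$.
\end{claim}

\begin{proof}
Suppose that $G'\in\cP_\T$ differs from $G$ in fewer than $w^2=n^2/L^2$ pairs. Choose $\omega\in\{0,1\}^h$ uniformly. Given $\omega$, choose one vertex from each class, independently and uniformly, subject to the condition that its string, if it has one, is a prefix of $\omega$. Let $U$ be the chosen set, with $a_i\in A_i$, $b_i\in B_i$ and $z_i\in Z_i$.

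Call a pair in $U$ \emph{protected} unless both of its vertices carry nonempty strings. A protected pair is uniformly distributed over the $w^2$ pairs between its two classes. So the expected number of protected pairs on which $G$ and $G'$ differ is less than $1$. Fix a choice of $U$ for which there are none.

The graph $G'[U]$ satisfies $\cP_\T$ and contains the hole $z_1\dots z_5$, so it has a valid frame. Some vertex of $U$ is adjacent on this hole to $z_1$ only, and another to $z_1$ and $z_2$ only. By Claim \ref{claim:frame}, the frame must be the restriction of the frame of $G$. All pairs containing a marker are protected, so the rules of $G'[U]$ are the restrictions of those of $G$.

The pairs $a_0b_j$ and $a_ib_0$ are protected, so they are edges of $G'$. We show by induction on $i+j$ that $a_ib_j\in E(G')$ for all $i,j\in[h]$. Indeed, $a_ib_{j-1}$, $a_{i-1}b_{j-1}$ and $a_{i-1}b_j$ are edges, and we apply (V5) to the rule $\rho(i,j,\omega_{\min(i,j)})$. In particular $a_hb_h\in E(G')$. The protected pairs $a_{h+1}b_h$ and $a_hb_{h+1}$ are also edges, so the last rule forces $a_{h+1}b_{h+1}\in E(G')$. But this pair is a protected non-edge.
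\end{proof}

Given a small $\eps$, take the largest $h$ with $L^{-2}\ge\eps$. Then $h=\Omega(\eps^{-1/4})$, and the two claims give $f_{\cP_\T}(\eps)\ge2^{h/2-1}$. This proves item 1. \qed

\subsection{Proof of item 2 of Theorem \ref{thm:undecidable}}\label{subsec:notiles}

Suppose that $\T$ does not tile $\mathbb Z^2$. By compactness, there is $D$ such that it does not tile a $D\times D$ square. By Lemma \ref{lem:sample}, it suffices to find, for every $\eps\in(0,\frac12)$, a $(2\eps,N,q)$-cover of $\cP_\T$ with $\log N$ and $\log q$ polynomial in $1/\eps$. Proposition \ref{prop:cover} supplies templates for the graphs satisfying $\cH_5$. So let $G$ be an $n$-vertex graph with a valid frame. We first simplify $G$, and then describe the result by a template.

\paragraph{Simplifying the graph.}
Delete the edges of the marker graph in all components with fewer than $\eps n$ vertices, and call the markers in these components \emph{idle}. This removes at most $\eps n^2$ edges, and the frame stays valid. We continue to denote the graph by $G$. The other components contain at most $1/\eps$ rules. They have at most $r/\eps$ twin classes, which we call \emph{marker classes}.

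A \emph{cell} is a nonempty set of the form $A_\rho^i\times B_\rho^j$ with $i,j\in\{0,1\}$. There are at most $4/\eps$ cells, and by (V2) distinct cells are disjoint. A rule is \emph{active} if all four of these products are nonempty. Its \emph{output} is then $A_\rho^1\times B_\rho^1$, and the other three products are its \emph{inputs}. Let $\C_0$ be the set of all cells. Let $\C_{d+1}$ be the set of outputs of the active rules whose three inputs lie in $\C_d$. By induction, $\C_0\supseteq\C_1\supseteq\cdots$.

\begin{claim}\label{claim:depth}
$\C_D=\emptyset$.
\end{claim}

\begin{proof}
By (V2), setting $\pi A_\rho^1=A_\rho^0$ and $\pi B_\rho^1=B_\rho^0$ for all active rules gives a well-defined map $\pi$. If $P\times Q\in\C_{d+1}$, then $\pi P\times Q$, $P\times\pi Q$ and $\pi P\times\pi Q$ lie in $\C_d$. Suppose that $P\times Q\in\C_D$. Then for $0\le i,j<D$ the cell $\pi^iP\times\pi^jQ$ lies in $\C_{D-\max(i,j)}\subseteq\C_1$, so it is the output of some active rule. Place the tile of this rule at $(-i,-j)$. By (V3) we obtain a tiling of a $D\times D$ square, a contradiction.
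\end{proof}

The \emph{height} of a cell is the largest $d$ for which it lies in $\C_d$. All heights are less than $D$. Every active rule has an input of smaller height than its output, for otherwise the output would lie in the next set $\C_d$. Fix one such input for each active rule, and call it the \emph{low input}.

A \emph{block} is the vertex set of a component, with at least one edge, of the bipartite graph in a cell. By (V4), each block spans a complete bipartite graph. Let $\rho$ be active, and let $a,a',b,b'$ satisfy the hypothesis of (V5). One of the edges $ab',a'b',a'b$ corresponds to the low input, and it lies in a block $\beta$. The edge $ab$ lies in a block $\beta'$ of the output. We say that $\beta$ \emph{triggers} $\beta'$ through $\rho$.

\begin{claim}\label{claim:trigger}
A block triggers at most one block through a given rule.
\end{claim}

\begin{proof}
Let $(a,a',b,b')$ and $(c,c',d,d')$ be two quadruples as above with the same block $\beta$. It suffices to show that $ad$ is an edge, since then $ab$ and $cd$ lie in one block. If $ab'$ and $cd'$ lie in $\beta$, then $a\,d'\,c'\,d$ is a walk. If $a'b'$ and $c'd'$ lie in $\beta$, then $a\,b'\,c'\,d$ is a walk. If $a'b$ and $c'd$ lie in $\beta$, then $a\,b'\,a'\,d$ is a walk. In each case (V5) applies.
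\end{proof}

Call a block \emph{kept} if it has at least $\eps^2n$ vertices, or if it can be reached from such a block by a sequence of triggerings. At most $4\eps^{-3}$ blocks have that many vertices. Each block triggers at most $1/\eps$ blocks, and triggering increases the height of the cell. So there are at most $4D\eps^{-D-2}$ kept blocks.

Obtain $G'$ by deleting the edges between $A$ and $B$ inside every block which is not kept. This removes at most $\eps^2n^2/4$ edges per cell, and so at most $\eps n^2$ edges in total. The frame of $G'$ is valid. Conditions (V1)--(V3) are unaffected, (V4) holds since we delete whole components, and (V5) holds since kept blocks trigger only kept blocks.

\paragraph{The template.}
List as $U_1,\dots,U_M$ the following subsets of $A\cup B$: the neighborhood in $B$ of each marker class in $A^*$, the neighborhood in $A$ of each marker class in $B^*$, and the kept blocks. Then $M\le M_0:=r/\eps+4D\eps^{-D-2}$. The six sets of every rule are on this list. The \emph{profile} of a vertex $v$ is $\{i:v\in U_i\}$. Call $p\subseteq[M]$ \emph{$A$-admissible} if for every $I\subseteq[M]$ with $|I|\le12$, the profile of some vertex of $A$ agrees with $p$ on $I$. Define $B$-admissible sets in the same way.

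The template has a label for each $Z_i$, an idle label for each of $A^*$ and $B^*$, and a label for each marker class. It also has the $A$-admissible and the $B$-admissible sets as labels for $A$ and $B$. On the pairs prescribed by the definition of a frame, $\varphi$ takes the prescribed values. For labels on opposite sides we define $\varphi$ as follows.
\begin{itemize}
\item An idle label has value $0$ with every marker label, and value $*$ with every admissible set.
\item Two marker classes have value $1$ if they are adjacent in $G'$, and value $0$ otherwise.
\item A marker class and an admissible set $p$ have value $1$ if $p$ contains the index of the neighborhood of the class, and value $0$ otherwise.
\item Let $p$ be $A$-admissible and $p'$ be $B$-admissible. Suppose that for some rule $\rho$ and $i,j\in\{0,1\}$, the index of $A_\rho^i$ is in $p$ and the index of $B_\rho^j$ is in $p'$. Then the value is $1$ if $p\cap p'$ contains the index of a kept block, and $0$ otherwise. If there are no such $\rho,i,j$, the value is $*$.
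\end{itemize}
Labeling the vertices of $A\cup B$ by their profiles shows that $G'$ fits this template. Here we use that cells are disjoint, so a pair lying in a cell and in a kept block lies in a kept block of that cell.

The template has $2^{O(M_0)}$ labels. It is determined by the graph on the marker classes, the meaning of each index, and the intersections of the profiles in $A$ and in $B$ with sets of at most $12$ indices. So only $2^{O(M_0^{12})}$ templates arise as $G$ varies. The following claim therefore completes the proof.

\begin{claim}\label{claim:sound}
Every graph $G''$ which fits the template has a valid frame.
\end{claim}

\begin{proof}
The labels define a frame of $G''$. Idle markers are isolated in the marker graph, and vertices labeled by the same marker class are twins. Hence (V1) holds. Moreover, every rule of $G''$ corresponds to a rule of $G'$ with the same tile, and membership in its six sets is read off from the labels.

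A violation of (V2) or (V3) consists of two rules and two vertices with admissible labels. It depends only on the membership of these vertices in the twelve sets of the two rules. By admissibility, we can replace the vertices by vertices of $G'$ with the same memberships. This would give a violation in $G'$.

Now let a rule $\rho$ and vertices $a,a',b,b'$ of $G''$ satisfy the hypothesis of (V4) or (V5). By the definition of $\varphi$, the labels at the two ends of each of $ab',a'b',a'b$ share the index of a kept block. Call these blocks $\beta_1,\beta_2,\beta_3$. Replace the four vertices by vertices $\hat a,\hat a',\hat b,\hat b'$ of $G'$ whose profiles agree with the respective labels on the six sets of $\rho$ and on $\beta_1,\beta_2,\beta_3$. The new vertices satisfy the same hypothesis in $G'$, so $\hat a\hat b$ lies in a kept block $\beta$.

The block $\beta$ does not depend on the choice of the new vertices. For (V4) it is $\beta_1$. For (V5) it is, by Claim \ref{claim:trigger}, the unique block triggered through $\rho$ by the $\beta_i$ which corresponds to the low input. So we may choose the new vertices again, now requiring agreement on $\beta$ as well. This involves only ten indices. It follows that the labels of $a$ and $b$ both contain the index of $\beta$, and so $ab$ is an edge of $G''$.
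\end{proof}

\end{document}
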